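\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{condition}[thm]{Condition}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\W}{\mathcal W}
\newcommand{\Y}{\mathcal Y}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\RHom}{R\mathrm{Hom}}
\newcommand{\Proof}{\noindent{\bf Proof:} }
\newcommand{\EndProof}{\nolinebreak\hfill$\Box$\medskip}

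\begin{document}
\begin{center}
{\large\bf Symplectic compactification of the integrable system of a\\
Lagrangian subvariety of a hyperk\"ahler variety}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
\noindent{\bf Abstract:}
Let $Y$ be a smooth Lagrangian subvariety of a projective hyperk\"ahler manifold $X$ with $b_2(X)\geq 4$. The Picard varieties of the deformations of $Y$ in $X$ form the integrable system of Donagi and Markman. We prove that this system extends to a Lagrangian fibration of a projective symplectic variety with terminal singularities, provided half the canonical class of $Y$ is integral modulo rational divisor classes of $X$ (Theorem \ref{thm-main}). Nothing is assumed about the degenerations of $Y$, the variation of its Picard variety, or the deformation type of $X$.

The second main result states that, if the Picard number of $X$ is at least $2$, then $X$ has a deformation quantization whose category of perfect modules is algebraic (Theorem \ref{thm-quantization}). It yields an algebraic deformation of the integrable system. We show that the deformed system contains a pseudoconcave domain, and deduce that the numerical Kodaira dimension vanishes.
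}

{\scriptsize\tableofcontents}

\section{Introduction}

\subsection{The main results}

Throughout the paper $X$ is a complex projective {\em hyperk\"ahler} manifold of dimension $2n$. Thus $\pi_1(X)$ is trivial, and $H^{2,0}(X)$ is spanned by a symplectic form $\sigma$. We denote the Beauville--Bogomolov form on $H^2(X)$ by $q$.

\begin{defi}{\rm
A normal variety is {\em symplectic} if its smooth locus carries a holomorphic symplectic form which extends holomorphically to a resolution of singularities \cite{beauville}.}
\end{defi}

Moduli spaces of sheaves on a $K3$ surface are the basic examples, and their description in terms of the surface is what makes possible the monodromy computations of \cite{markman}. One would like to obtain symplectic varieties in the same way from a hyperk\"ahler manifold of any dimension. We treat the analogue of the compactified Jacobian of a linear system of curves.

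Let $Y\subset X$ be a smooth connected Lagrangian subvariety. Set $m:=h^{1,0}(Y)$ and assume that $m>0$. Let $B$ be the connected component of $[Y]$ in the open subset of the Hilbert scheme of $X$ parametrizing smooth subvarieties. It is smooth of dimension $m$, and its members $Y_b$ are Lagrangian \cite{voisin,donagi-markman}. Let $\Y\to B$ be the universal family and set
\[
J\ :=\ \Pic^0(\Y/B).
\]
Donagi and Markman constructed a symplectic form $\tau$ on $J$, for which $J\to B$ is a Lagrangian fibration \cite[Section 8]{donagi-markman}. The problem is to find a symplectic compactification. We solve it under the following topological condition.

\begin{condition}\label{cond-spin}
There is a class $\lambda\in\NS(X)_\QQ$, such that $\frac12c_1(K_Y)+\lambda|_Y$ is the class in $H^2(Y,\QQ)$ of a line bundle.
\end{condition}

The condition holds if $Y$ is spin. It also holds if $c_1(K_Y)$ is the restriction of a rational class on $X$, and so for every atomic Lagrangian in the sense of \cite{beckmann}.

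\begin{thm}\label{thm-main}
Assume that $b_2(X)\geq4$ and that $Y$ satisfies Condition \ref{cond-spin}. There exist a projective symplectic variety $\overline J$ with $\QQ$-factorial terminal singularities, a normal projective variety $\widehat B$ containing $B$ as a dense open subset, and a morphism $\overline J\to\widehat B$, whose restriction over $B$ is $J\to B$. The symplectic form of $\overline J$ restricts to $\tau$.
\end{thm}

The theorem is reduced in section \ref{sec-reduction} to a statement about the numerical Kodaira dimension of $J$. We do not assert that $\overline J$ is smooth. We have not been able to remove Condition \ref{cond-spin}, which is needed in order to quantize a line bundle on $Y$.

When $Y$ is the Fano surface of a hyperplane section of a general cubic fourfold, a smooth compactification was found by Laza, Sacc\`a and Voisin \cite{lsv}. Sacc\`a \cite{sacca} and Liu, Liu and Xu \cite{llx} used the minimal model program to prove general compactification criteria, and the latter authors treated the Fano surfaces of planes in cubic fivefolds. These criteria take as input a symplectic extension of the fibration over the complement of a subset of codimension two in a compact base, and so require a study of the degenerate fibers in each case. The proof below constructs no such extension. See \cite{bms} for a survey of Lagrangian fibrations and of sheaves on hyperk\"ahler varieties.

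Set $R:=\CC[[\hbar]]$. A {\em quantization} of $(X,\sigma)$ is a sheaf $\A$ of flat and complete $R$-algebras with $\A/\hbar\A=\OO_X$, whose commutator induces the Poisson bracket of $\sigma$. It has a {\em period} $\Per(\A)\in[\sigma]+\hbar H^2(X,\CC)[[\hbar]]$. Quantizations are formal objects, and the usual method of algebraization is unavailable, since only finitely many powers of an ample line bundle can deform to $\A$-modules.

\begin{thm}\label{thm-quantization}
Assume that the Picard number of $X$ is at least $2$, and let $\lambda\in\NS(X)_\QQ$. There exist a quantization $\A$ and a locally free $\A$-module $\G$ of finite rank, with the following properties.
\begin{enumerate}
\item $\Per(\A)=[\sigma]+\hbar x+\hbar^2\kappa[\bar\sigma]$, with $x\in\lambda+\NS(X)$ and $\kappa\in\CC$.
\item The vector bundle $\G/\hbar\G$ generates $D^b(X)$ as a thick subcategory.
\item The dg algebra $\RHom_\A(\G,\G)$ is smooth and proper over $R$.
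\end{enumerate}
\end{thm}

The proof is given in section \ref{sec-quantization}. The idea is to replace the powers of a polarization by a chain of line bundles lying on a hyperbola $q=\mathrm{const}$. The algebraization problem for quantizations was raised by Kontsevich \cite{kontsevich}, who obtained positive results under the assumption that $H^1(\OO)$ and $H^2(\OO)$ vanish.

\subsection{Constraints on Lagrangian subvarieties}

Let $\Theta(X)\subset H^2(X,\QQ)$ be the transcendental Hodge structure. A finite morphism is {\em quasi-\'etale} if it is \'etale in codimension one.

\begin{cor}\label{cor-structure}
In the situation of Theorem \ref{thm-main}, the variety $\overline J$ has a quasi-\'etale cover $A\times\prod J_i$, where $A$ is an abelian variety and each $J_i$ is an irreducible symplectic variety with a Lagrangian fibration. Furthermore,
\[
b_2(J_i)\ \geq\ \dim\Theta(X)+2,
\]
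and $\Theta(X)$ embeds in $H^2(A,\QQ)$, unless $A$ is a point. If $A$ is a point, then $B$ is birational to a rationally connected variety.
\end{cor}

\begin{cor}\label{cor-k3n}
Let $X$ be a very general polarized deformation of the Hilbert scheme of $n\geq2$ points on a $K3$ surface, and let $Y$ satisfy Condition \ref{cond-spin}. Then $m\neq1$. If $m<256$, then $B$ is birational to a rationally connected variety, and $\overline J$ is covered by a product of irreducible symplectic varieties with $b_2\geq24$.
\end{cor}

Both corollaries are proven in section \ref{sec-corollaries}. Note also that Theorem \ref{thm-main} applies to a smooth fiber of any Lagrangian fibration of $X$. It then compactifies the dual fibration, with no hypothesis on the base or on the singular fibers.

\subsection{The numerical Kodaira dimension of the integrable system}
\label{sec-reduction}

Let $\kappa_\sigma$ denote Nakayama's numerical Kodaira dimension \cite{nakayama}. A smooth projective variety $V$ satisfies $\kappa_\sigma(V)\leq0$ if and only if $h^0(V,kK_V+D)$ is bounded as $k\to\infty$, for every ample divisor $D$. This is a birational invariant. Fix a smooth projective compactification $\widetilde J$ of $J$. The form $\tau$ extends holomorphically to $\widetilde J$ (Lemma \ref{lemma-tau}).

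\begin{thm}\label{thm-kappa}
Under the assumptions of Theorem \ref{thm-main}, $\kappa_\sigma(\widetilde J)=0$.
\end{thm}

\noindent{\bf Proof of Theorem \ref{thm-main}, assuming Theorem \ref{thm-kappa}:}
The divisor of $\tau^m$ is an effective canonical divisor disjoint from $J$. Since $\kappa_\sigma(\widetilde J)=0$, a minimal model program with scaling ends with a $\QQ$-factorial terminal variety $J'$ with numerically trivial canonical class \cite{druel}. Each step modifies only the support of the canonical divisor, so $J\subset J'$. The divisor of $\tau^m$ on $J'$ is effective and numerically trivial, hence zero. Thus $J'$ is symplectic.

Let $D\subset J'$ be the closure of the preimage of a general hyperplane section of $B$. The base locus of $|D|$ has codimension at least two and misses $J$. The divisor $D$ is trivial on the fibers of $J\to B$, so $\kappa(D)=\kappa_\sigma(D)=m$ \cite[V.4.1]{nakayama}. For small $\epsilon>0$, the klt pair $(J',\epsilon D)$ therefore has a good minimal model $\overline J$ \cite[Theorem 4.3]{gongyo-lehmann}, which is reached by a minimal model program with scaling. The steps are flops supported in the base locus of $|D|$. Hence $\overline J$ is $\QQ$-factorial, terminal and symplectic, and it contains $J$. Let $\overline J\to\widehat B$ be the contraction defined by $D$. It induces an open immersion $B\to\widehat B$. Its fiber over $b\in B$ is connected and contains $J_b$ as an open and closed subset, so it is equal to $J_b$.
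\EndProof

The proof of Theorem \ref{thm-kappa} has two parts. We first deform an \'etale cover of $J$ to a moduli space of $\A$-modules. The deformation is algebraic, by Theorem \ref{thm-quantization}, and it destroys the fibration. On a nearby fiber, the Levi form of a function coming from $B$ is computed, to leading order, by its Hessian for the real affine structure of $B$. We then show that the boundary of $B$ is concave for this affine structure. The nearby fiber thus contains a pseudoconcave domain with trivial canonical bundle, and Andreotti's finiteness theorem bounds $h^0(kK+D)$.

That moduli of quantized Lagrangians should deform an integrable system is an idea of Kontsevich and Soibelman \cite{kontsevich-soibelman}; see \cite{abp} for formal results on abelian fibrations. The affine structure of $B$ was studied by Hitchin \cite{hitchin}.

Section \ref{sec-system} contains background on $J$ and $B$. Theorem \ref{thm-quantization} is proven in section \ref{sec-quantization}, and the deformation is constructed in section \ref{sec-moduli}. Section \ref{sec-concavity} is devoted to concavity, and section \ref{sec-proofs} completes the proofs.

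\subsection{Notation}

We fix an ample class $H$ on $X$ and a K\"ahler form in this class. We identify $\Pic(X)$ with $\NS(X)$, and use the same letter for a line bundle on $Y_b$ and for its direct image on $X$. The symbols $O(\cdot)$, $o(\cdot)$ and $\asymp$ refer to locally uniform estimates.

\section{The integrable system of a Lagrangian subvariety}
\label{sec-system}

A vector $\xi\in T^{1,0}_bB$ is a holomorphic normal field along $Y_b$. Set $\alpha_\xi:=\sigma(\xi,\cdot)|_{Y_b}$. The map $\xi\mapsto\alpha_\xi$ is an isomorphism onto $H^{1,0}(Y_b)$. We identify the real tangent space with $H^1(Y_b,\RR)$ by
\begin{equation}\label{eq-real-tangent}
\xi+\bar\xi\ \longmapsto\ \alpha_\xi+\overline{\alpha_\xi}.
\end{equation}
The Gauss--Manin connection $\nabla$ becomes a flat connection on $TB$. On a tubular neighborhood of $Y_b$ we can write $\sigma=d\beta$, and then $\alpha_\xi=\nabla_\xi[\beta|_{Y_b}]$. Hence
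\begin{equation}\label{eq-symmetry}
\nabla_\xi\alpha_\eta\ =\ \nabla_\eta\alpha_\xi
\end{equation}
for commuting holomorphic vector fields, and $\nabla$ is torsion free. Given a real function $\varphi$, set $\Hess\,\varphi(v,v'):=vv'\varphi-(\nabla_vv')\varphi$.

Let $\xi$ be a holomorphic vector field, and set $v_1:=\xi+\bar\xi$ and $v_2:=i(\xi-\bar\xi)$. Under (\ref{eq-real-tangent}) we have
\begin{equation}\label{eq-acceleration}
\nabla_{v_1}v_1=-\nabla_{v_2}v_2=2\,\mathrm{Re}(\nabla_\xi\alpha_\xi),\qquad
\nabla_{v_1}v_2=2\,\mathrm{Re}(i\nabla_\xi\alpha_\xi).
\end{equation}
Consequently,
\begin{equation}\label{eq-hessian-levi}
\Hess\,\varphi(v_1,v_1)+\Hess\,\varphi(v_2,v_2)\ =\ 4\,\partial\bar\partial\varphi(\xi,\bar\xi).
\end{equation}

\begin{lemma}\label{lemma-tau}
There is a morphism of Hodge structures $\theta:H^2(X,\QQ)\to H^2(\widetilde J,\QQ)$, such that the holomorphic form $\tau:=\theta(\sigma)$ is symplectic on $J$, and the fibers of $J\to B$ are Lagrangian.
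\end{lemma}

\Proof
This is the construction of \cite{donagi-markman}, written as a correspondence. A power $\mathcal P$ of the Poincar\'e bundle exists on $\Y\times_BJ$. Extend it to a smooth projective compactification admitting morphisms $e$ to $X$ and $p$ to $\widetilde J$. Set
\[
\theta(a):=p_*\bigl(e^*(a\cup H^{n-1})\cup c_1(\mathcal P)\bigr).
\]
As $\sigma$ vanishes on $Y_b$, the form $\tau$ vanishes on $J_b$. It pairs a lift of $\xi\in T_b^{1,0}B$ with a vertical vector $\gamma\in H^1(Y_b,\OO)$ by a fixed non-zero multiple of $\int_{Y_b}\alpha_\xi\wedge\gamma\wedge H^{n-1}$. This pairing is perfect, by the Hard Lefschetz theorem.
\EndProof

\section{Algebraic quantizations}
\label{sec-quantization}

In this section and the next, the Picard number of $X$ is at least $2$.

\subsection{Chains of classes on a hyperbola}

\begin{lemma}\label{lemma-chain}
Let $\lambda\in\NS(X)_\QQ$ and $\ell\geq1$. There exist $d_1,\dots,d_\ell\in\NS(X)_\QQ$, such that $q(d_i)$ is independent of $i$, the class $d_j-d_i$ is ample for $j>i$, and all the $kd_i$ belong to $\lambda+\NS(X)$ for infinitely many positive integers $k$.
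\end{lemma}

\Proof
The non-zero classes orthogonal to some ample class form a non-empty open cone. Choose $w\in\lambda+\NS(X)$ in this cone, and an ample integral class $h$ orthogonal to $w$. Set $a:=-q(w)>0$, $b:=q(h)$, and
\[
d(t)\ :=\ \frac{(a+t^2b)\,w+2ta\,h}{a-t^2b}.
\]
Then $q(d(t))=q(w)$, $d(0)=w$, and $d'(0)=2h$. So $d(t')-d(t)$ is ample, for $t<t'$ close to $0$. Let $\nu>0$ be an integer with $\nu w\in\NS(X)$. Choose rational numbers $t_1<\dots<t_\ell$, which are small in $\RR$ and in $\QQ_p$, for every prime $p$ dividing $\nu$. Set $d_i:=d(t_i)$. The denominators of the classes $d_i-w$ are prime to $\nu$. Any $k\equiv1$ modulo $\nu$, which is divisible by these denominators, has the required property.
\EndProof

\subsection{Summary of known results on quantization}

The period of an exterior product of quantizations is the sum of the periods, and $\Per(\A^{op})=-\Per(\A)$. We choose the sign of the first Chern class in de Rham cohomology so that part \ref{item-bgkp} below holds as stated.

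\begin{thm}\label{thm-known}
\begin{enumerate}
\item\label{item-bk}
{\rm(\cite{nest-tsygan}, \cite[Theorem 1.8]{bk})}
For every $x\in H^{1,1}(X)$ there is a quantization $\A_x$ with $\Per(\A_x)=[\sigma]+\hbar x+f_x[\bar\sigma]$, for some $f_x\in\hbar R$.
\item\label{item-bgkp}
{\rm(\cite[Theorem 1.1.4]{bgkp})}
Let $\A$ be a quantization of a projective symplectic manifold, with period $\sum\hbar^i\omega_i$. A line bundle $L$ on a smooth Lagrangian subvariety $Z$ deforms to an $R$-flat complete $\A$-module if and only if
\[
c_1(L)-\tfrac12c_1(K_Z)=\omega_1|_Z,\qquad\mbox{and}\qquad\omega_i|_Z=0\ \mbox{ for } i\geq2.
\]
\item\label{item-bnt}
{\rm(\cite{bnt})}
Let $\A$ be a quantization of $X$. The trace density maps the negative cyclic complex of $\A[\hbar^{-1}]$ to $\prod_{p\geq0}\CC((\hbar))_X[2n-2p]$. On periodic cyclic homology it sends the class of $1$ to $\widehat A\cdot\exp(\Per(\A)/\hbar)$, up to the normalization of the period by a non-zero constant. Here $\widehat A$ is a universal power series in the Chern classes of $X$ with constant term $1$.
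\end{enumerate}
\end{thm}

\begin{lemma}\label{lemma-quadric}
There is a set $\Sigma\subset\CC$ of at most $n$ elements, such that for every $x\in H^{1,1}(X)$ we have $f_x=\kappa_x\hbar^2$, with $\kappa_x\in\CC$ and $q(x)+2\kappa_x\,q(\sigma,\bar\sigma)\in\Sigma$.
\end{lemma}

\Proof
The class of $1$ comes from negative cyclic homology. Its image in part \ref{item-bnt} of Theorem \ref{thm-known} thus has no component of degree larger than $2n$. In particular, its integral over $X$ vanishes. By the Fujiki relations for Chern classes \cite{huybrechts}, this integral is a fixed polynomial of degree $n$ in $q(\Per(\A_x))/\hbar^2$. Let $\Sigma$ be its set of roots. The lemma follows, since $q(\Per(\A_x))=\hbar^2q(x)+2f_x\,q(\sigma,\bar\sigma)$.
\EndProof

\subsection{Proof of Theorem \ref{thm-quantization}}

{\bf Step I:} (The module $\G$.) Set $N:=4n$, and apply Lemma \ref{lemma-chain} with $\ell=n(2N+1)$. Let $k$ be one of the integers provided there. By Lemma \ref{lemma-quadric}, the number $\kappa_x$ takes the same value on $2N+1$ of the classes $x=kd_i$. Denote them by $x_{-N},\dots,x_N$, in increasing order. Set $\A:=\A_{x_0}$.

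Let $L_i$ be the line bundle with class $x_0-x_i$. Apply part \ref{item-bgkp} of Theorem \ref{thm-known} to the diagonal $\Delta$ of $X\times X$ and the quantization $\A\boxtimes\A_{x_i}^{op}$. It shows that $L_i$ deforms to a bimodule, and so to a locally free $\A$-module $\mathcal L_i$. Take $\mathcal L_0=\A$, and set $\G:=\bigoplus_i\mathcal L_i$.

\medskip\noindent
{\bf Step II:} (A resolution of the diagonal.) On $W:=X\times X$ set $P_j:=L_j\boxtimes L_{-j}^\vee$, for $0\leq j\leq N$, and $Q_j:=P_{j-1}\otimes P_j^{-1}$. The class of $Q_j$ is $k$ times an ample rational class, taken from a finite list independent of $k$. Let $K_0$ be the ideal of $\Delta$, and define inductively
\[
F_j:=K_{j-1}\otimes P_j^{-1},\qquad K_j:=\ker\bigl[H^0(F_j)\otimes P_j\to K_{j-1}\bigr].
\]
Let $I_{i,i+1}$ be the ideal of the partial diagonal in $W^j$, where the $i$-th and $(i+1)$-st points coincide. It is flat over each of these two factors. Induction on $j$ shows that $F_j$ is the direct image, under the last projection, of
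\[
pr_1^*K_0\otimes I_{1,2}\otimes\cdots\otimes I_{j-1,j}\otimes(Q_1\boxtimes\cdots\boxtimes Q_j).
\]
Only the last factor depends on $k$. Choose $k$ large. Serre's vanishing theorem on $W^j$, in its absolute and relative forms, shows that $F_j$ is $0$-regular with respect to a fixed very ample line bundle. So $F_j$ is globally generated and has no higher cohomology. We get an exact sequence
\begin{equation}\label{eq-resolution}
0\to K_N\to H^0(F_N)\otimes P_N\to\cdots\to H^0(F_1)\otimes P_1\to P_0\to\OO_\Delta\to0.
\end{equation}

\noindent
{\bf Step III:} (Lifting the resolution.) Quantize $W$ by $\A\boxtimes\A^{op}$. Then $\OO_\Delta$ deforms to the diagonal bimodule $\A$, and $P_j$ deforms to $\mathcal P_j:=\mathcal L_j\boxtimes\mathcal L_{-j}^\vee$. Let $\K_0$ be the kernel of $\mathcal P_0\to\A$. Suppose given an $R$-flat lift $\K_{j-1}$ of $K_{j-1}$. Since $H^1(F_j)=0$, every homomorphism $P_j\to K_{j-1}$ lifts to $\mathcal P_j\to\K_{j-1}$. Lifts of a basis define a surjection, whose kernel $\K_j$ is a flat lift of $K_j$. Thus (\ref{eq-resolution}) lifts to an exact sequence of bimodules.

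The class of this sequence lies in $\Ext^{N+1}(\A,\K_N)$. This group vanishes, by Nakayama's lemma, since $\Ext^i_W(\OO_\Delta,K_N)=0$ for $i>\dim W=N$. Hence the diagonal bimodule is a direct summand, in the derived category, of a finite complex of sums of the $\mathcal P_j$.

We conclude by the standard argument with a resolution of the diagonal. Modulo $\hbar$, the associated integral transforms exhibit every object of $D^b(X)$ as a summand of an object built from the $L_j$. This proves part 2. Set $E:=\RHom_\A(\G,\G)$. It is perfect over $R$, being complete with finite dimensional reduction. The functor $\RHom(\G\boxtimes\G^\vee,\bullet)$ sends $\A$ to $E$, and sends $\mathcal P_j$ to a summand of $E\otimes_RE^{op}$. So $E$ is a perfect bimodule over itself, which proves part 3.
\EndProof

\section{Moduli of quantized line bundles}
\label{sec-moduli}

Given a small ball $U\subset B$, identify the groups $H^1(Y_b,\ZZ)$, $b\in U$, and set $T:=H^1(Y_b,\RR)/H^1(Y_b,\ZZ)$. We regard $v\in T$ as the unitary local system $\exp(2\pi iv)$.

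\begin{prop}\label{prop-deformation}
Assume Condition \ref{cond-spin}. There exist a smooth curve $C$, a point $0\in C$ with a local coordinate $\delta$, and a smooth morphism of finite type $\M\to C$ from an algebraic space, with the following properties.
\begin{enumerate}
\item\label{item-fiber}
The fiber $M$ over $0$ is a connected component $f:M\to B$ of $\Pic(\Y/B)$. It admits a finite \'etale morphism onto $J$.
\item\label{item-hausdorff}
Every compact subset of $M$ has a neighborhood in $\M(\CC)$ which is a Hausdorff complex manifold.
\item\label{item-action}
The action of $T$ on $f^{-1}(U)$ by tensor product extends to an action, by holomorphic automorphisms over $\CC[\delta]/(\delta^3)$, on the thickening of $f^{-1}(U)$ in $\M$ defined by $\delta^3$. The actions agree over intersections of balls.
\item\label{item-derivative}
Let $\zeta_v$ be the holomorphic vector field of this action associated to $v$, extended complex linearly to $v\in H^1(Y_b,\CC)$. Let $\xi\in T_b^{1,0}B$. Along any section through a point of $f^{-1}(b)$ we have
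\[
\zeta_{\alpha_\xi}\equiv\delta\,\zeta'\pmod{\delta^2},\qquad\mbox{where}\quad f_*\zeta'=\pm2\pi i\,\xi,
\]
with a universal sign.
\end{enumerate}
\end{prop}

\Proof
Take $\A$, $\G$ and $x$ as in Theorem \ref{thm-quantization}, with $\lambda$ as in Condition \ref{cond-spin}, and set $E:=\RHom_\A(\G,\G)$. Call a perfect module {\em simple} if its endomorphisms are scalar and its negative self-extensions vanish. Since $E$ is smooth and proper, the simple $E$-modules are parametrized by an algebraic space $\mathfrak M$, locally of finite presentation over $R$, whose formation commutes with base change \cite[Corollary 3.22]{toen-vaquie}. Its closed fiber is the space of simple objects of $D^b(X)$.

Let $M$ be a connected component of $\Pic(\Y/B)$ consisting of line bundles of rational class $\frac12c_1(K_{Y_b})+x|_{Y_b}$. It exists, by Condition \ref{cond-spin}. Being a line bundle on a smooth subvariety is an open condition in flat families of sheaves, so $M$ is open in the closed fiber of $\mathfrak M$. For sufficiently divisible $a$, the map $L\mapsto L^{2a}\otimes K_{Y_b}^{-a}\otimes\OO_X(-2ax)$ is a finite \'etale morphism $M\to J$.

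We claim that $\mathfrak M$ is smooth over $R$ along $M$. The class $[\bar\sigma]$ vanishes on $Y_b$. So every $L\in M$ deforms to an $\A$-module $\F$, by part \ref{item-bgkp} of Theorem \ref{thm-known}, and $\RHom_\A(\G,\F)$ is an $R$-point of $\mathfrak M$ through $L$. Since $M$ is smooth, $\mathfrak M$ is \'etale locally a closed subscheme of a smooth $R$-scheme with the same connected closed fiber. Suppose that $\hbar^kg$ belongs to its ideal, with $g$ not divisible by $\hbar$. Then $g$ vanishes at all the above $R$-points, and so on the whole closed fiber. This is a contradiction, and the claim follows.

\medskip\noindent
\ref{item-fiber}) The algebra $E$ descends to a smooth and proper dg algebra over a finitely generated $\CC[\hbar]$-subalgebra $R_0\subset R$ \cite{toen}. Choose a quasi-compact smooth open subspace of $\mathfrak M$ with closed fiber $M$. After enlarging $R_0$, it descends to a smooth open subspace of the moduli space over $R_0$. Artin approximation \cite{artin} provides an \'etale neighborhood $C$ of $0$ in the affine line, and a homomorphism $R_0\to\OO(C)$ sending $\hbar$ to the coordinate $\delta$, which agrees with the inclusion modulo $\hbar^3$. Let $\M$ be the pullback of the open subspace to $C$. It agrees with $\mathfrak M$ along $M$ modulo $\delta^3$.

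\medskip\noindent
\ref{item-hausdorff}) Two points of $M$ have no negative extensions, they have at most a line of homomorphisms, and a non-zero homomorphism between them is an isomorphism. By semicontinuity the same holds on a neighborhood of $M\times M$ in $\M\times_C\M$, so the diagonal is a closed immersion there. The statement follows by compactness.

\medskip\noindent
\ref{item-action}) The sheaf $\A/\hbar^3$ is given by bidifferential operators, and so has an analytification. Let $S$ be an analytic space over $R/\hbar^3$. Locally on $S$, the functor $\RHom(\G,\bullet)$ is an equivalence between $S$-families of perfect analytic $\A$-modules and $S$-families of perfect $E$-modules. This follows from the resolution of the diagonal in section \ref{sec-quantization} and GAGA for the bundles $L_i\otimes L_j^{-1}$. Choose a tubular neighborhood in $X$, which retracts onto each $Y_b$, $b\in U$. A module supported in it can be tensored with any local system of rank one on it. We get a holomorphic action of the identity component of $H^1(Y_b,\CC^*)$, and in particular an action of $T$.

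\medskip\noindent
\ref{item-derivative}) Modulo $\hbar^2$, a section through $L$ is a flat $\A/\hbar^2$-module $\F$ with reduction $L$. Choose an open cover, on which $\alpha_\xi=dg_i$, and set $v_{ij}:=g_i-g_j\in\CC$. Up to the factor $\pm2\pi i$, the vector $\zeta_{\alpha_\xi}$ is the class of the self-extension of $\F$ having local splittings $s_i$ with $s_i-s_j=v_{ij}$. Lift $g_i$ to a local section $\tilde g_i$ of $\A$, and set $s_i':=s_i-\tilde g_i$. The maps $s_i'$ are $R$-linear, they agree modulo $\hbar$, and
\[
s_i'(au)-as_i'(u)\ =\ [a,\tilde g_i]\,u\ =\ \hbar\{a,\tilde g_i\}\,u,\qquad a\in\A,\ u\in\F.
\]
The extension class is thus $\hbar$ times a class in $\Ext^1_X(L,L)$, whose image in $H^0(\mathcal Ext^1(L,L))=H^0(N_{Y_b/X})$ is the normal component of the Hamiltonian field of $\tilde g_i$. This normal field is $\pm\xi$, and the map to $H^0(N_{Y_b/X})$ is $f_*$.
\EndProof

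\section{Pseudoconcavity via the affine structure of the base}
\label{sec-concavity}

The following proposition uses neither Condition \ref{cond-spin} nor any assumption on the Picard number.

\begin{prop}\label{prop-concave}
There is a smooth real function $\varphi$ on an open subset of $B$, such that $\{\varphi\leq0\}$ is compact, $\{\varphi<0\}$ is non-empty, and at every point of $\{\varphi=0\}$ we have $d\varphi\neq0$ and $\Hess\,\varphi(v,v)<0$ for some $v\in\ker d\varphi$.
\end{prop}

It is proven in section \ref{sec-concave-domain}, after a study of the boundary of $B$.

\subsection{The affine structure near a divisor}

Let $\overline B$ be the normalization of the closure of $B$ in the Chow variety of $X$. It contains $B$ as an open subset. Let $\|\xi\|$ be the Hodge norm of $\alpha_\xi$. Since $\sigma$ is non-degenerate and $X$ is compact, $\|\xi\|$ is comparable, uniformly on $B$, to the $L^2$-norm of the normal field $\xi$. We use the same symbol for the dual norm.

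\begin{lemma}\label{lemma-boundary}
Let $Z\subset\overline B$ be a prime divisor. Near almost every point of $Z$ there are holomorphic coordinates $(w,z_1,\dots,z_{m-1})$ with $Z=\{w=0\}$, a rational number $c>0$, and $l\in\{-1,0,1\}$, such that the field $e:=w\,\partial/\partial w$ satisfies, as $w\to0$,
\begin{eqnarray}
\label{eq-euler}
&\|e\|^2\asymp|w|^{2c}\,\bigl|\log|w|\bigr|^l,\qquad\|\nabla_e\alpha_e-c\,\alpha_e\|=o(\|e\|),&\\
\label{eq-dual-norms}
&\|dz_j\|=O(1),\qquad\|dw/w\|=O(1/\|e\|).&
\end{eqnarray}
\end{lemma}

\Proof
We first choose the $z_j$. Fix a cycle parametrized by $Z$, and a chart $P\times P'\subset X$, with $P$ and $P'$ polydiscs of dimension $n$, in which the nearby cycles are finite branched covers of $P$. Given $u\in P$ and a holomorphic function $g$ on the chart, the sum of the values of $g$ on the fiber over $u$ is a holomorphic function $z$ on an open subset of $\overline B$. It is holomorphic in $u$ as well. The mean value property thus yields $z(b)=\int_{Y_b}\gamma$, where $\gamma$ is the product of $g$ and a fixed compactly supported top form on $P$. The volume of $Y_b$ is constant, so
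\[
|dz(\xi)|\ =\ \Bigl|\int_{Y_b}\iota_\xi d\gamma\Bigr|\ \leq\ \mathrm{const}\cdot\|\xi\|.
\]
Such functions separate nearby cycles, and $\overline B$ is finite over the Chow variety. Hence $m-1$ of them restrict to coordinates on $Z$, away from a proper analytic subset. These are the $z_j$. Let $w$ be any local equation of $Z$.

The local monodromy is quasi-unipotent, and the Gauss--Manin connection is regular. For a holomorphic vector field $\xi$ on our neighborhood, the section $\alpha_\xi$ therefore has a convergent expansion
\[
\alpha_\xi\ =\ \sum_aw^{a}\,w^{\mathsf N}u_a(z).
\]
Here $a$ runs over a discrete subset of $\QQ$ which is bounded below, $u_a$ is holomorphic with values in the multivalued flat sections, and $\mathsf N$ is a multiple of the logarithm of the unipotent part of the monodromy. The weight filtration is $W_0=\mathrm{Im}\,\mathsf N\subset W_1=\ker\mathsf N\subset W_2$. Schmid's norm estimate \cite[Theorem 6.6]{schmid} states that $\|w^{\mathsf N}u\|^2\asymp|\log|w||^{i-1}$, for $u\in W_i\setminus W_{i-1}$.

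Let $c$ be the leading exponent of $\alpha_e$. Away from a proper analytic subset of $Z$, the vector $u_c(z)$ is non-zero and has constant weight. The operator $\nabla_e$ acts on $u_a$ by $a+\mathsf N$, and $\mathsf N$ lowers weights. This proves (\ref{eq-euler}). The area of a small disc $z=\mathrm{const}$ is finite, being a multiple of the integral of $\sigma\wedge\bar\sigma\wedge H^{n-1}$ over the family of cycles. As $l\geq-1$, it follows that $c>0$.

Set $\partial_j:=\partial/\partial z_j$. By (\ref{eq-symmetry}), the expansion of $\nabla_e\alpha_{\partial_j}=\nabla_{\partial_j}\alpha_e$ has only positive exponents. So the expansion of $\alpha_{\partial_j}$ has no negative exponents, and its term $u_0$ lies in $\ker\mathsf N$. Hence $\|\partial_j\|$ is bounded. Now let $\xi=ye+\sum y_j\partial_j$ be a unit vector. Then $y_j=dz_j(\xi)$ is bounded, and thus so is $|y|\cdot\|e\|$. This proves (\ref{eq-dual-norms}).
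\EndProof

\subsection{Proof of Proposition \ref{prop-concave}}
\label{sec-concave-domain}

Choose a very ample line bundle on $\overline B$, with a Fubini--Study metric, and a non-zero section $s$ vanishing on $\overline B\setminus B$, with $|s|\leq1$. Choose general sections $t=(t_1,\dots,t_{m-1})$. They cut out transversally a smooth curve $\Gamma$ in the smooth locus of $\overline B$. It meets $\{s=0\}$ in finitely many points, at each of which Lemma \ref{lemma-boundary} applies. At such a point let $\mu$ be the order of $s$ along $\{w=0\}$. Fix $\epsilon>0$, such that $\mu\epsilon<\min(1,c)$ at all these points. On $\{s\neq0\}$ set
\[
\varphi\ :=\ \log(|t|^2+\eta)-\epsilon\log|s|^2-\log r^2.
\]
We first fix a small $r>0$, such that $0$ is a regular value of $\varphi$ when $\eta=0$, and then let $\eta>0$ be small. The set $\{\varphi\leq0\}$ is compact and lies in the tube $|t|\leq r$ around $\Gamma$, and $\{\varphi<0\}$ is non-empty. We check the condition on $\{\varphi=0\}$ in two regions.

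\medskip\noindent
{\bf Case I:} $|s|\leq s_0$, where $s_0$ is small and independent of $\eta$. Use the coordinates of Lemma \ref{lemma-boundary}, and set $v_1:=e+\bar e$ and $v_2:=i(e-\bar e)$. On the level set, the function $u:=|t|^2+\eta$ satisfies $u\asymp|w|^{2\mu\epsilon}$. The first coordinate derivatives of $\log u$ are $O(u^{-1/2})$, and the second are $O(u^{-1})$. Since $\mu\epsilon<1$, we get
\[
v_1\varphi=-2\mu\epsilon+o(1),\qquad v_2\varphi=o(1),\qquad v_iv_j\varphi=o(1),
\]
as $w\to0$, uniformly in $\eta$. Since also $\mu\epsilon<c$, the estimates (\ref{eq-euler}) and (\ref{eq-dual-norms}) give $\|d\varphi\|=O(1/\|e\|)$. By (\ref{eq-acceleration}) and (\ref{eq-euler}), each $\nabla_{v_i}v_j$ has norm $O(\|e\|)$, and $\nabla_{v_2}v_2=-cv_1+o(\|e\|)$. Hence all the entries $\Hess\,\varphi(v_i,v_j)$ are bounded, and
\[
\Hess\,\varphi(v_2,v_2)\ =\ -2\mu\epsilon c+o(1).
\]
The kernel of $d\varphi$ contains a vector $v_2+o(1)v_1$, on which the Hessian is negative if $s_0$ is small.

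\medskip\noindent
{\bf Case II:} $|s|\geq s_0$. If $m=1$, the level set misses this region for small $\eta$. Assume $m\geq2$. By compactness, it suffices to treat $\eta=0$. Through each point of the level set passes a smooth surface, on which $[t_1:\dots:t_{m-1}]$ is constant. On this surface $\varphi=\log|t_j|^2-\epsilon\log|s|^2+\mathrm{const}$, for some $j$. Its Levi form there is $-(1-\epsilon)$ times the curvature of the line bundle, and so is negative definite. Choose a non-zero $\xi$ tangent to the surface with $\partial\varphi(\xi)=0$. By (\ref{eq-hessian-levi}), one of $\xi+\bar\xi$ and $i(\xi-\bar\xi)$ is the required vector.
\EndProof

\subsection{The Levi form on a nearby fiber}

Call a non-empty relatively compact open subset $\{\psi<0\}$ of a complex manifold {\em pseudoconcave}, if at every boundary point $d\psi\neq0$ and $\partial\bar\partial\psi$ has a negative eigenvalue on $\ker\partial\psi$.

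\begin{prop}\label{prop-pseudoconcave}
Let $\M$ be as in Proposition \ref{prop-deformation}, and let $\mathcal U$ be a neighborhood of $M$ in the classical topology. For all sufficiently small real $\delta\neq0$, the fiber $\M_\delta\cap\mathcal U$ contains a Hausdorff open subset with a pseudoconcave domain.
\end{prop}

\Proof
Let $\varphi$ be as in Proposition \ref{prop-concave}. Trivialize the family smoothly near the compact set $f^{-1}\{\varphi\leq0\}$, over a real interval of values of $\delta$. The tori $T$ act on smooth functions modulo $\delta^3$. Average $f^*\varphi$ over $T$. The local averages agree, so we get a smooth real function $\psi$, which equals $f^*\varphi$ at $\delta=0$ and is invariant modulo $\delta^3$.

Let $v\in H^1(Y_b,\RR)$, and regard it also as a flat vector field on $U$. Let $\chi$ be any real function, which is invariant modulo $\delta^2$ and equals $f^*\chi_0$ at $\delta=0$. We claim that
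\begin{equation}\label{eq-zeta-chi}
\zeta_v\chi\ =\ \pm2\pi i\,\delta\,f^*(v\chi_0)+O(\delta^2).
\end{equation}
At a given $b$, write $v=\alpha+\bar\alpha$, with $\alpha=\alpha_\xi$. Invariance states that $\zeta_v+\overline{\zeta_v}$ annihilates $\chi$ modulo $\delta^2$, for all real $v$. Hence so does $\zeta_\alpha+\overline{\zeta_{\bar\alpha}}$. Conjugating, we get $\zeta_{\bar\alpha}\chi\equiv-\overline{\zeta_\alpha\chi}$. Along a section through a point over $b$ we have $\zeta_\alpha\chi\equiv\pm2\pi i\,\delta\,\xi\chi_0$, by part \ref{item-derivative} of Proposition \ref{prop-deformation}. Adding the two congruences gives (\ref{eq-zeta-chi}), as $\delta$ is real.

Modulo $\delta^3$, the function $\zeta_v\psi$ is invariant and equal to $-\overline{\zeta_v}\psi$. Thus $\zeta_v\psi\equiv\pm2\pi i\,\delta\chi$, where $\chi$ is as above, with $\chi_0=v\varphi$. The field $\zeta_v$ is holomorphic modulo $\delta^3$. A second application of (\ref{eq-zeta-chi}) yields, on $\M_\delta$,
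\begin{equation}\label{eq-levi}
\partial\bar\partial\psi(\zeta_v,\overline{\zeta_v})\ =\ -\zeta_v\zeta_v\psi+O(\delta^3)\ =\ 4\pi^2\delta^2\,\Hess\,\varphi(v,v)+O(\delta^3).
\end{equation}

A point of $\{\psi=0\}$ in $\M_\delta$ lies over a point $b$ close to $\{\varphi=0\}$. By compactness, there is a unit vector $v\in\ker d_b\varphi$, on which the Hessian is bounded above by a fixed negative constant. Then $\zeta_v\psi=O(\delta^2)$. Choose a bounded $(1,0)$-vector $h$ with $\partial\psi(h)=1$. The vector $\zeta_v-(\zeta_v\psi)h$ lies in $\ker\partial\psi$. Moreover, $\partial\bar\partial\psi(\zeta_v,\bar h)=O(\delta)$, since at $\delta=0$ the vector $\zeta_v$ is vertical and $\psi$ is a pullback. So the correction changes (\ref{eq-levi}) only by $O(\delta^3)$, and $\{\psi<0\}$ is pseudoconcave.
\EndProof

\section{Proof of Theorem \ref{thm-kappa} and of the corollaries}
\label{sec-proofs}

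\subsection{Proof of Theorem \ref{thm-kappa}}

We will use the following two results.

\begin{thm}\label{thm-tools}
\begin{enumerate}
\item\label{item-andreotti}
{\rm(\cite{andreotti})}
If a connected complex manifold contains a pseudoconcave domain, then every holomorphic line bundle on it has a finite dimensional space of sections.
\item\label{item-nakayama}
{\rm(\cite[Chapter VI, Section 4]{nakayama})}
Let $\W\to C$ be a projective morphism with connected fibers from a smooth variety onto a smooth curve, and let $V$ be a resolution of a component of a fiber. Then $\kappa_\sigma(V)\leq\kappa_\sigma(\W_\delta)$, for all $\delta$ outside a countable set.
\end{enumerate}
\end{thm}

Since $\tau^m\neq0$, it suffices to prove that $\kappa_\sigma(\widetilde J)\leq0$.

\medskip\noindent
{\bf Case I:} The Picard number of $X$ is at least $2$. Let $\M\to C$ be as in Proposition \ref{prop-deformation}, with $\M$ irreducible and $C$ affine. Choose a smooth variety $\W$, projective over $C$ and birational to $\M$, such that the divisor $M$ corresponds to a smooth component $V$ of $\W_0$. This component has multiplicity one. After replacing $C$ by an \'etale neighborhood of $0$, we may thus assume that the fibers of $\W$ are connected.

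The pullback of $\tau^m$ to $M$ vanishes nowhere, and extends to a section of $\omega_V\subset\omega_{\W_0}$. The first higher direct image of $\omega_\W$ on $C$ is torsion free \cite{kollar}. The section therefore lifts to a relative canonical form $\Omega$ on $\W$.

The birational map $\M\dashrightarrow\W$ is defined in codimension one. So $\Omega$ pulls back to a relative canonical form on $\M$, which has no zeros on a neighborhood $\mathcal U$ of $M$. Similarly, an ample divisor $D$ on $\W$ pulls back to a divisor $D'$ on $\M$. For all but finitely many $\delta$, and for all $k$, pullback and division by $\Omega^k$ give an injection
\[
H^0(\W_\delta,kK_{\W_\delta}+D)\ \hookrightarrow\ H^0(\mathcal V,D'),
\]
where $\mathcal V$ is any non-empty open subset of $\M_\delta\cap\mathcal U$. For small real $\delta\neq0$ we can choose $\mathcal V$ connected and containing a pseudoconcave domain, by Proposition \ref{prop-pseudoconcave}. The right hand side is then finite dimensional, by part \ref{item-andreotti} of Theorem \ref{thm-tools}, and it is independent of $k$. The same holds for all multiples of $D$. Thus $\kappa_\sigma(\W_\delta)\leq0$ for uncountably many $\delta$, and $\kappa_\sigma(V)\leq0$, by part \ref{item-nakayama}. Finally, $\kappa_\sigma(\widetilde J)\leq\kappa_\sigma(V)$, since $V$ admits a generically finite dominant rational map to $\widetilde J$.

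\medskip\noindent
{\bf Case II:} The Picard number of $X$ is $1$. The kernel of $H^2(X,\QQ)\to H^2(Y,\QQ)$ is a Hodge substructure containing $\sigma$ but not $H$, so it is $H^\perp$. By Voisin's theorem \cite{voisin}, the deformation space of the pair $(X,Y)$ maps smoothly onto that of $(X,H)$. The latter has dimension $b_2(X)-3\geq1$.

Choose an algebraic family $(X_s,Y_s)$ over a smooth curve $S$, through $(X,Y)$, with non-constant period map. Condition \ref{cond-spin} holds for every member, since $\lambda$ is a multiple of $H$, and so the integral class $\frac12c_1(K_Y)+\lambda|_Y$ remains of type $(1,1)$. The relative Picard varieties form a smooth family over $S$. Compactify the component containing $J$ to a smooth variety $\W$, projective over $S$. After a base change, its general fibers are connected and birational to the integrable systems of such pairs.

The points of $S$ where the Picard number is at least $2$ are dense \cite{oguiso}. Choose one over which $\W$ is smooth. The fiber there has $\kappa_\sigma\leq0$, by Case I. So does the very general fiber, by the upper semicontinuity of $h^0$. Part \ref{item-nakayama} of Theorem \ref{thm-tools} now gives $\kappa_\sigma(\widetilde J)\leq0$.
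\EndProof

\subsection{Proof of Corollaries \ref{cor-structure} and \ref{cor-k3n}}
\label{sec-corollaries}

\noindent{\bf Proof of Corollary \ref{cor-structure}:}
By the singular Beauville--Bogomolov decomposition \cite{horing-peternell}, $\overline J$ has a quasi-\'etale cover which is a product of an abelian variety, irreducible symplectic varieties, and Calabi--Yau varieties without two-forms. The pullback of $\tau$ is a sum of forms on the factors, each of which is symplectic. So the last type of factor does not occur.

An ample line bundle on $\widehat B$ pulls back to an exterior product of semiample line bundles, as $H^1(J_i,\OO)=0$. The induced fibration is thus a product of fibrations $A\to A'$ and $J_i\to B_i$. Its general fiber is Lagrangian, hence so are the general fibers on each factor. In particular, $J_i$ has Picard number at least $2$.

Compose the map $\theta$ of Lemma \ref{lemma-tau} with the pullback to a resolution of the cover, and project to the second cohomology of a resolution of one factor. The composition is non-zero on $\sigma$, so it identifies the simple Hodge structure $\Theta(X)$ with the smallest rational Hodge substructure containing the symplectic form of that factor. As $J_i$ has rational singularities, this substructure lies in $H^2(J_i,\QQ)$ \cite{bakker-lehn}. The inequality for $b_2(J_i)$ and the statement about $A$ follow. Each $B_i$ is a Fano variety with klt singularities \cite{schwald}, and so is rationally connected \cite{zhang}. The last statement follows, since $A'\times\prod B_i$ dominates $\widehat B$.
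\EndProof

\noindent{\bf Proof of Corollary \ref{cor-k3n}:}
Here $\Theta(X)$ has dimension $22$, and its Hodge group is the special orthogonal group. Thus $b_2(J_i)\geq24$, and no $J_i$ is a surface. If $A$ is not a point, then $H^1(A,\CC)$ contains a half-spin representation of $\mathfrak{so}(22)$ \cite{vangeemen-voisin}, so $\dim A\geq512$. Both statements follow, since $\dim\overline J=2m$.
\EndProof

\end{document}
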